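\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{theoremB*}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bM}{\mathbf{M}}
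\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{A canonical bundle formula and Baily--Borel compactifications over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J32, 14D22, 14G45, 13A35, 14E30}

\begin{abstract}
We study the moduli part of the canonical bundle formula in mixed characteristic. We show that the Hodge bundle is ample on every regular moduli space of smooth polarized Calabi--Yau varieties over $\bZ$. We also show that the Baily--Borel compactification of Bakker--Filipazzi--Mauri--Tsimerman extends to a projective $\bZ$-scheme containing this moduli space. No prime is inverted and no fiber is assumed to be Frobenius split. Both results follow from a canonical bundle formula for Calabi--Yau fibrations over $\bZ$, which we prove by lifting sections from a closed fiber using Bhatt's vanishing theorem.
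\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a positivity question that arises both in the theory of Frobenius splittings and in the study of moduli spaces.

Suppose that $f : X \to W$ is a fibration whose general fiber has trivial canonical bundle. A \emph{canonical bundle formula} is an expression
\[
K_X \sim_{\bQ} f^*(K_W + \Delta_W), \qquad \Delta_W \geq 0.
\]
One would like $\Delta_W$ to consist of a fixed part, recording the singular fibers, and a moduli part which moves freely. In characteristic $p>0$, Das and Schwede \cite[Theorem B]{DS} obtained such a formula when the generic fiber is Frobenius split, and they used it to describe the $F$-different. Their divisor $\Delta_W$ is canonical, and it passes through the smooth fibers which are not Frobenius split. To move the $F$-different off a given point they let $p$ vary and assume the weak ordinarity conjecture \cite[Theorem C]{DS}.

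\begin{question}[The canonical bundle formula perspective]
Suppose that $f$ is defined over $\bZ$.
\begin{itemize}
\item Is there a canonical bundle formula over $\bZ$, covering all characteristics at once?
\item Can its moduli part be moved off a given smooth fiber of characteristic $p$, even if that fiber is not Frobenius split?
\end{itemize}
\end{question}

Where $f$ is smooth, the moduli part is the Hodge bundle $\lambda = f_*\omega_{X/W}$. We recall what is known about it in characteristic zero.

\begin{theorem*}[{\cite{Vie}, \cite[Theorem 1.5, Corollary 1.8]{BFMT}}]
Over $\mathbb{C}$, the moduli part of a Calabi--Yau fibration is b-semiample. The Hodge bundle is ample on a moduli space $S$ of smooth polarized Calabi--Yau varieties, and it extends to an ample $\bQ$-line bundle on a canonical normal projective compactification $S^{\mathrm{BB}}$.
\end{theorem*}

See also \cite{HuLS}. Over $\bZ$, the corresponding statements for abelian varieties are due to Moret-Bailly \cite{MB} and Faltings--Chai \cite{FC}, and rest on theta functions. For K3 surfaces, ampleness was deduced from the abelian case through the Kuga--Satake construction, with restrictions on the characteristic \cite{Mau, MP}. Neither tool is available for a general Calabi--Yau variety. Spreading out from characteristic zero says nothing at a finite but unspecified set of primes.

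\begin{question}[The moduli perspective]
Suppose that $S$ is a moduli space of polarized Calabi--Yau varieties over $\bZ$.
\begin{itemize}
\item Is $\lambda$ ample on $S$?
\item Does $S$ embed in a projective model of $S_{\bQ}^{\mathrm{BB}}$ on which $\lambda$ remains ample?
\end{itemize}
\end{question}

We answer both questions at the regular points of the base, in every dimension and at every prime. In what follows, a Calabi--Yau variety is any smooth projective variety with trivial canonical bundle. \emph{Finite moduli} means that a polarized fiber occurs only finitely many times in the family; see Definition~\ref{def.family}.

\begin{theoremA*}\textnormal{[Theorem~\ref{thm.BB}]}
Let $\cS$ be a normal connected separated Deligne--Mumford stack, flat and of finite type over $\bZ$, carrying a polarized Calabi--Yau family with finite moduli. Let $S$ be its coarse space and let $S^\circ \subseteq S$ be the image of the regular locus of $\cS$. Then there is an open immersion of $S^\circ$ into a normal flat projective $\bZ$-scheme $S^*$ such that
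\begin{itemize}
\item[(a)] $\lambda$ extends to an ample $\bQ$-line bundle on $S^*$, and
\item[(b)] $S^*_{\bQ} = S_{\bQ}^{\mathrm{BB}}$.
\end{itemize}
In particular, if $\cS$ is regular then $S$ is quasi-projective over $\bZ$ and $\lambda$ is ample on $S$.
\end{theoremA*}

The same argument gives a canonical bundle formula which allows degenerate fibers of any kind.

\begin{theoremB*}\textnormal{[Corollary~\ref{cor.CBF}]}
Let $f : X \to B$ be a morphism of normal integral flat projective $\bZ$-schemes with $f_*\O_X = \O_B$, such that $K_X$ is linearly equivalent to the pullback of a Cartier divisor. Let $A$ be an ample divisor on $B$, and let $b \in B$ be a regular closed point over which $f$ is smooth.
\begin{itemize}
\item[(a)] For every rational $t>0$ there is a $\bQ$-divisor $\Delta_B \geq 0$ with $b \notin \Supp \Delta_B$ and $K_X + t f^*A \sim_{\bQ} f^*(K_B + \Delta_B)$.
\item[(b)] If $f$ has finite moduli at $b$ for some polarization, then there are a rational $\delta>0$ and a $\bQ$-divisor $\Delta_B \geq 0$ with $b \notin \Supp \Delta_B$ and
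\[
K_X \sim_{\bQ} f^*(K_B + \Delta_B + \delta A).
\]
\end{itemize}
\end{theoremB*}

\begin{remark}
We do not prove the full b-semiampleness conjecture over $\bZ$. We also say nothing at the non-regular points of $\cS$, and the model $S^*$ depends on choices. See Section~\ref{sec.questions}.
\end{remark}

Witaszek \cite{Wit} showed that semiampleness on a proper $\bZ$-scheme can be checked separately in characteristic zero and in each characteristic $p$. This does not apply here, because $S$ is not proper. The difficulty is to produce sections of powers of $\lambda$ over $\bZ$ which do not vanish modulo $p$.

Our strategy is Viehweg's \cite{Vie}. The use of fiber powers, the determinantal divisor on them, and the self-improving estimate for an ample twist are all due to him. Lemma~\ref{lem.Gamma} plays the role of the ampleness lemma of Koll\'ar \cite{Kol90} and Viehweg. Frobenius versions of such arguments in characteristic $p$ appear in \cite{Pat, Eji}. In place of Kawamata--Viehweg vanishing we use Bhatt's theorem on absolute integral closures \cite{Bha}, following the lifting and global generation arguments of \cite{BMP, TY, HLS}. The point of Section~\ref{sec.lifting} is that a single Frobenius computation on one closed fiber lifts \emph{all} sections on \emph{all} of its powers, at a cost independent of the power. For this we need neither a resolution of singularities nor semistable reduction in mixed characteristic.

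\section{Preliminaries}

\begin{convention}
All schemes of finite type are separated. If $Z$ is a normal integral scheme, flat and of finite type over $\bZ$ or $\bZ_p$, then $\omega_Z = \O_Z(K_Z)$ is its canonical sheaf relative to that ring. We often write line bundles additively. A $\bQ$-divisor is \emph{free at} a regular point $b$ if it is $\bQ$-linearly equivalent to an effective $\bQ$-divisor whose support avoids $b$. For $X \to B$ and a line bundle $L$ on $X$, we write $X^j$ for the $j$-fold fiber power, $L_i$ for the pullback of $L$ from the $i$th factor, and $L^{\boxtimes j} = L_1 + \dots + L_j$. Projective bundles parametrize quotients.
\end{convention}

\subsection{Calabi--Yau families}

\begin{definition}\label{def.family}
A \emph{polarized Calabi--Yau family} is a smooth projective morphism $f : X \to U$, with geometrically connected fibers of dimension $n \geq 1$, together with an $f$-ample line bundle $L$, such that $\omega_{X/U} \cong f^*\lambda$ for a line bundle $\lambda$ on $U$. Thus $\lambda = f_*\omega_{X/U}$.

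Let $b \in U$ be a closed point and $\bar b \in U(\overline{k(b)})$ a geometric point over it. The family has \emph{finite moduli at $b$} if, for each $m \geq 1$, only finitely many $s \in U(\overline{k(b)})$ satisfy $(X_s, mL_s) \cong (X_{\bar b}, mL_{\bar b})$. It has \emph{finite moduli} if this holds at all closed points. For a stack we count isomorphism classes of points.
\end{definition}

A polarized Calabi--Yau variety over an algebraically closed field has only finitely many automorphisms. Indeed, they form a linear algebraic group. If this group were infinite it would contain $\mathbb{G}_a$ or $\mathbb{G}_m$. The variety would then be ruled by Rosenlicht's theorem, and a smooth projective ruled variety has no nonzero regular form of top degree.

\subsection{Vanishing and duality}

For a proper $\bZ_p$-scheme $Z$, put $H^i_p(Z,-) = H^i(R\Gamma_{(p)} R\Gamma(Z,-))$. If $Z$ is normal, integral and flat over $\bZ_p$ and $M$ is a line bundle, then by Grothendieck duality and local duality
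\[
H^{\dim Z}_p(Z,-M) \quad\text{is Matlis dual to}\quad H^0(Z, \omega_Z(M)).
\]
Let $Z^+$ denote the normalization of $Z$ in an algebraic closure of its function field. Every $\bQ$-Cartier $\bQ$-divisor on $Z$ becomes Cartier on some finite cover, and so it defines a line bundle on $Z^+$.

\begin{theorem}[{\cite{Bha}, \cite[Corollary 3.7]{BMP}}]\label{thm.Bhatt}
Let $Z$ be a normal integral flat projective $\bZ_p$-scheme and $N$ a big and semiample $\bQ$-Cartier $\bQ$-divisor on $Z$. Then $H^i_p(Z^+, -N) = 0$ for all $i < \dim Z$.
\end{theorem}

The cited statement is for line bundles. We apply it on a finite cover where $N$ is Cartier.

\subsection{Models and the moduli part}\label{subsec.models}

\begin{definition}
Let $R$ be a DVR, essentially of finite type over $\bZ$, with fraction field $K$ of characteristic zero. Let $(X_K,L)$ be a polarized Calabi--Yau variety over $K$. A \emph{$K$-trivial model} is a normal flat projective $R$-scheme $\cX$ with generic fiber $X_K$, such that $\omega_{\cX/R} \cong \O_{\cX}$ and a positive multiple of $L$ extends to an ample line bundle. Its \emph{Hodge lattice} is $H^0(\cX,\omega_{\cX/R}) \subseteq H^0(X_K,\omega_{X_K})$. We call the model \emph{log canonical} if $R \supseteq \bQ$ and $(\cX,\cX_0)$ is log canonical, where $\cX_0$ is the special fiber.
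\end{definition}

The following facts from characteristic zero are used only in Section~\ref{sec.BB}.

\begin{itemize}
\item[(M1)] Suppose $R \supseteq \bQ$ and $t \in R$ is a uniformizer. For $e$ sufficiently divisible there is a log canonical $K$-trivial model over $R[t^{1/e}]$. To construct it, normalize the base change of an SNC model, pass to a minimal model \cite{Fuj}, and take the ample model of an extension of $L$ \cite{BCHM}. Compare \cite{KX}.

\item[(M2)] Let $K$ be the function field of a variety over $\bQ$. The moduli b-divisor $\bM$ of $X_K$ commutes with pullback along finite extensions of $K$ \cite{Amb04, Amb05}. Along a divisor over which there is a log canonical $K$-trivial model, $\bM$ is given by the Hodge lattice. If $B$ is a smooth projective model of $K$ and $X_K$ extends to a Calabi--Yau family over the complement of an SNC divisor, then $\bM$ descends to $B$ \cite{Kaw}, \cite[Theorem 8.3.7]{Kol07}.

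\item[(M3)] The b-divisor $\bM$ is b-semiample \cite[Theorem 1.5]{BFMT}.
\end{itemize}

Now let $\cS$ and $S$ be as in Theorem A, and fix $r>0$ such that $r\lambda$ descends to a line bundle on $S$. For $r \mid k$, a rational section of $k\lambda$ on $S$ has \emph{moderate growth} if it is a section of $k\bM$ over one, and hence any, finite extension of $K(S)$ over which the generic fiber is defined. These sections form a graded ring $C_{\bQ}$. It is the ring of invariants of a section ring of $\bM$ over a finite Galois extension, so it is normal, and it is finitely generated by (M3). The Baily--Borel compactification is $S_{\bQ}^{\mathrm{BB}} = \Proj C_{\bQ}$. It is denoted with the superscript BBH in \cite{BFMT}.

\section{Lifting sections from a closed fiber}\label{sec.lifting}

\begin{definition}
Let $Y$ be a smooth integral projective variety of dimension $m$ over a finite field, $H$ a line bundle and $\Theta \geq 0$ a $\bQ$-divisor on $Y$. We call $(Y,\Theta,H)$ \emph{$+$-injective} if
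\[
H^m(Y,-H) \to H^m\big(Y', \pi^*(\Theta - H)\big)
\]
is injective for every finite surjection $\pi : Y' \to Y$ from a normal integral scheme such that $\pi^*\Theta$ is Cartier.
\end{definition}

\begin{lemma}\label{lem.fiber}
Let $W$ be a smooth, geometrically integral projective variety of dimension $w \geq 1$ over a finite field of characteristic $p$. Let $H$ be an ample line bundle such that the Frobenius map $H^w(W,-H) \to H^w(W,-qH)$ is injective for every power $q$ of $p$. Let $\Gamma \in |kH|$, and let $\Gamma^{(\nu)}$ be the sum of the pullbacks of $\Gamma$ to $W^\nu$. Then there is a power $q_0 > k$ of $p$ such that
\[
\big(W^\nu, \tfrac{1}{q_0}\Gamma^{(\nu)}, H^{\boxtimes \nu}\big)
\]
is $+$-injective for every $\nu \geq 1$.
\end{lemma}

\begin{proof}
We first record a general fact. Let $Y$ be smooth and projective of dimension $m \geq 1$, let $H_Y$ be ample, and let $D$ be an effective divisor. For $e \gg 0$ the map $\O_Y \to F^e_*\O_Y(D)$ is locally split, and if $D=0$ we may take $e=1$. Fix such an $e$. The cokernel $\mathcal{C}$ is locally free, so $H^{m-1}(Y, \mathcal{C}(-lH_Y)) = 0$ for $l \gg 0$. Hence
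\begin{equation}\label{eq.split}
H^m(Y,-lH_Y) \to H^m(Y,-p^e l H_Y + D) \quad \text{is injective for all } l \gg 0.
\end{equation}

Apply \eqref{eq.split} to $(W,\Gamma)$ with $l$ a large power of $p$, and put $q_0 = p^e l$. Together with the hypothesis, this shows that $H^w(W,-H) \to H^w(W,-q_0H + \Gamma)$ is injective. We have $q_0H - \Gamma \sim (q_0-k)H$, and we may take $q_0 - k$ as large as we like. So \eqref{eq.split} with $D=0$ shows that
\[
H^w(W,-H) \to H^w\big(W,-q(q_0H-\Gamma)\big)
\]
is injective for every power $q$ of $p$.

Now put $Y = W^\nu$, $m = \nu w$, $H_Y = H^{\boxtimes\nu}$ and $\Theta = \frac{1}{q_0}\Gamma^{(\nu)}$. The ground field is perfect, so tensor powers of the last map are injective. By the K\"unneth formula, a nonzero class $\eta \in H^m(Y,-H_Y)$ has nonzero image
\[
\eta_q \in H^m\big(Y, qq_0(\Theta - H_Y)\big) \cong H^m\big(Y,-q(q_0-k)H_Y\big)
\]
for every $q$.

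Suppose that $\eta$ maps to zero in $H^m(Y',\pi^*(\Theta - H_Y))$. Applying Frobenius on $Y'$, we get $\pi^*\eta_q = 0$ for all $q$. A $K(Y)$-linear retraction $K(Y') \to K(Y)$ maps $\pi_*\O_{Y'}$ into $\O_Y(D)$ for some effective divisor $D$. Therefore every $\eta_q$ maps to zero in $H^m(Y, qq_0(\Theta-H_Y) + D)$. Choose $e$ for this $D$ as in \eqref{eq.split}. The vanishing of the image of $\eta_{qp^e}$ says that $\eta_q$ is in the kernel of \eqref{eq.split} with $l = q(q_0-k)$. For $q \gg 0$ this is a contradiction.
\end{proof}

The last paragraph is the usual proof, due to Hochster and Huneke, that plus closure is contained in tight closure. What matters for us is that $q_0$ does not depend on $\nu$.

\begin{proposition}\label{prop.lift}
Let $g : Z \to B$ be a surjective morphism of normal integral flat projective $\bZ_p$-schemes, and put $d = \dim B$. Let $b \in B$ be a regular closed point such that $g$ is smooth over a neighborhood of $b$ and $Y = g^{-1}(b)$ is integral. Let $A$ be an ample line bundle on $B$ such that $\mathfrak{m}_b \otimes A$ is globally generated. Suppose that $M$ is a line bundle on $Z$ and $\Theta \geq 0$ is a $\bQ$-Cartier $\bQ$-divisor whose support does not contain $Y$, such that
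\begin{itemize}
\item[(i)] $M - \Theta - d\, g^*A$ is big and semiample, and
\item[(ii)] $(Y,\Theta|_Y, M|_Y)$ is $+$-injective.
\end{itemize}
Then $H^0(Z,\omega_Z(M)) \to H^0(Y, \omega_Z(M)|_Y)$ is surjective.
\end{proposition}

\begin{proof}
Let $m = \dim Y$, so that $\dim Z = m+d$. Choose $d$ sections of $A$ which generate $\mathfrak{m}_b$ at $b$, and let $\cK$ be their Koszul complex. Its term in degree $-j$ is a direct sum of copies of $\O_B(-jA)$, for $0 \leq j \leq d$. The point $b$ is isolated in the support of $\cK$, and $\cK$ resolves $k(b)$ near $b$. Hence $k(b)$ is a direct summand of $\cK$ in the derived category. Since $g$ is flat over $b$, the sheaf $\O_Y$ is a direct summand of $g^*\cK$.

Put $N = -M + d\,g^*A$. The composition $\O_Y \to g^*\cK \to \O_Z(-d\,g^*A)[d]$, twisted by $N$, gives a map
\[
\partial : H^m(Y,N|_Y) \to H^{m+d}_p(Z,-M).
\]
The Koszul resolution identifies $\mathcal{E}xt^d(N|_Y,\omega_Z)$ with $\omega_Z(M)|_Y$. Under this identification $\partial$ is Matlis dual to the restriction map in the statement. So we must show that $\partial$ is injective.

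Let $N^+$ be the line bundle $N + \Theta$ on $Z^+$. Since $\Theta \geq 0$, it receives a map from $N$. By (i) and Theorem~\ref{thm.Bhatt}, every term of $g^*\cK \otimes N^+$ has $H^i_p = 0$ for $i < m+d$. The subcomplex formed by the terms in degrees $>-d$ therefore has $H^m_p = 0$, and so
\[
H^m_p(Z^+, g^*\cK \otimes N^+) \to H^{m+d}_p(Z^+, \Theta - M)
\]
is injective. Thus a class $\eta \in \ker\partial$ maps to zero in the direct summand $H^m(\O_Y \otimes^{\mathbf L}_{\O_Z} N^+)$ of the left side.

Choose an integral closed subscheme $Y^+ \subseteq Z^+$ mapping onto $Y$. There is a map $\O_Y \otimes^{\mathbf L} N^+ \to N^+|_{Y^+}$, so $\eta$ maps to zero in $H^m(Y^+,N^+|_{Y^+})$. As $Y^+$ is a limit of finite covers of $Y$, the class $\eta$ already dies on one of them, which we may take to be normal. Finally $N|_Y \cong -M|_Y$, so $\eta = 0$ by (ii).
\end{proof}

\section{A determinantal divisor on a fiber power}

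\begin{setting}\label{set.flat}
Let $B$ be a normal integral flat projective $\bZ_p$-scheme and $V$ a vector bundle of rank $\rho$ on $B$. Let $\overline X \subseteq \bP(V)$ be a closed subscheme which is flat over $B$, with projection $f$ and $L = \O(1)$. Assume that over a nonempty open set $U \subseteq B$, the pair $(\overline X, L)$ is a polarized Calabi--Yau family, $V = f_*L$, and $L$ has no higher cohomology on the fibers. Fix a regular closed point $b \in U$, and an ample line bundle $A$ on $B$ with $\mathfrak{m}_b \otimes A$ globally generated. Let $D$ be a $\bQ$-divisor representing $\frac{1}{\rho}\det V$. Set $\gamma = 1$ if the family has finite moduli at $b$, and $\gamma = 0$ otherwise.
\end{setting}

Each fiber power $\overline X^{j}$ is flat over $B$ with integral generic fiber, so it is integral. We omit pullbacks from $B$ from the notation.

\begin{lemma}\label{lem.Gamma}
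In Setting~\ref{set.flat}, there are integers $a,k > 0$ and an effective Cartier divisor $\Gamma$ on $\overline X^{a}$, not containing the fiber $X_b^a$, which is the divisor of a section of the line bundle
\[
k\,(L^{\boxtimes a} - aD) - \gamma A.
\]
\end{lemma}

\begin{proof}
Take $a > \rho$. For each subset $I \subseteq \{1,\dots,a\}$ with $\rho$ elements, the determinant of $V \to \bigoplus_{i\in I} L_i$ is a section of $\sum_{i \in I} L_i - \det V$. The product $\Pi$ of these determinants is a section of $c\,(L^{\boxtimes a} - aD)$, where $c = \binom{a-1}{\rho-1}$. Since $X_{\bar b}$ spans $\bP(V_{\bar b})$, the section $\Pi$ does not vanish identically on $X_b^a$. If $\gamma=0$ we take $\Gamma = \operatorname{div}\Pi$.

Suppose that $\gamma = 1$, and let $\Omega = \{\Pi \neq 0\} \subseteq \overline X^a$. At a point $(s;x_1,\dots,x_a)$ of $\Omega$, the points $x_1,\dots,x_{\rho+1}$ form a projective frame, which identifies $\bP(V_s)$ with $\bP^{\rho-1}$. In this frame all coordinates of the remaining points are nonzero. Their affine coordinates define a morphism $u : \Omega \to \mathbb{A}^N_{\bZ_p}$.

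Let $d_0$ be the degree of the fibers of $f$. Take $a$ large, and choose a geometric point $x = (\bar b; x_1,\dots,x_a)$ of $\Omega$ such that every form of degree $d_0$ vanishing at $x_1,\dots,x_a$ vanishes on $X_{\bar b}$. A general point has this property.

\begin{claim}
The morphism $u$ is quasi-finite at $x$.
\end{claim}
\begin{proof}[Proof of claim]
Suppose that $(s;y_1,\dots,y_a) \in \Omega(\overline{k(b)})$ has the same image as $x$, with $s \in U$. Use the two frames to place $X_s$ and $X_{\bar b}$ in the same $\bP^{\rho-1}$. Then $y_i = x_i$ for all $i$. A variety of degree $d_0$ is cut out set-theoretically by forms of degree $d_0$. The forms cutting out $X_s$ vanish at the $x_i$, and hence on $X_{\bar b}$. Thus $X_{\bar b} \subseteq X_s$, and the two varieties are equal. We obtain an isomorphism $(X_{\bar b},L_{\bar b}) \cong (X_s,L_s)$ taking $x_i$ to $y_i$. There are finitely many possible $s$, and finitely many isomorphisms for each of them. This proves the claim.
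\end{proof}

By Zariski's main theorem \cite[Tag 03GW]{Stacks}, the quasi-finite locus of $u$ is the preimage of an open subset of the normalization of $\mathbb{A}^N_{\bZ_p}$ in $\Omega$, and it maps isomorphically onto that subset. This normalization is affine. So there is a function $h \in H^0(\Omega,\O_\Omega)$ such that $\Omega_h$ is an affine neighborhood of $x$. Choose a section of $-A$ on $\Omega_h$ which does not vanish at $x$. After multiplication by a power of $h$ it extends to $\Omega$. After further multiplication by a positive power of $\Pi$ it extends to $\overline X^a$. Let $\Gamma$ be the divisor of this extension.
\end{proof}

\section{A canonical bundle formula over the integers}

Over $U$, duality identifies $(R^nf_*\O(-L))^\vee$ with $V \otimes \lambda$. The following hypothesis on this identification is all that we need to know about the degenerate fibers.

\begin{proposition}\label{prop.main}
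In Setting~\ref{set.flat}, assume the following.
\begin{itemize}
\item[(i)] $H^n(X_b,-L) \to H^n(X_b,-qL)$ is injective for every power $q$ of $p$.
\item[(ii)] $\Lambda$ is a Cartier divisor on $B$ extending $\lambda$, and the identification above extends to a map $(R^nf_*\O(-L))^\vee \to V(\Lambda)$ on $B$.
\end{itemize}
Then there is a rational $\delta_0 > 0$ such that $\Lambda + tA$ is free at $b$ for every rational $t > -\gamma\delta_0$.
\end{proposition}

\begin{proof}
Let $a$, $k$ and $\Gamma$ be as in Lemma~\ref{lem.Gamma}. By (i) and the K\"unneth formula, Lemma~\ref{lem.fiber} applies to $W = X_b^a$, $H = L^{\boxtimes a}|_W$ and $\Gamma|_W$. Let $q_0 > k$ be the number it provides, and put
\[
\theta = \frac{k}{q_0} \in (0,1), \qquad \delta_0 = \frac{1}{aq_0}, \qquad G_\infty = -D + \frac{1}{\theta}\,(\Lambda - \gamma\delta_0 A).
\]
Also put $d = \dim B$, and fix an inclusion $\omega_B \subseteq \O_B(c_0A)$, with $c_0 \geq 0$, which is an equality at $b$.

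\begin{claim}\label{clm.lattice}
Let $Z \to \overline X^j$ be a projective birational morphism from a normal integral scheme, which is an isomorphism over a neighborhood of $b$. Let $g : Z \to B$ be the projection. Then there is an inclusion
\[
g_*\omega_Z(L^{\boxtimes j}) \subseteq \omega_B \otimes V^{\otimes j}(j\Lambda)
\]
which is an equality near $b$.
\end{claim}
\begin{proof}[Proof of claim]
Near $b$ the two sides are identified by the K\"unneth formula. The left side is torsion free and the right side is reflexive. So it suffices to check the inclusion over the local ring $R$ of a codimension one point of $B$. There $Z_R$ is flat of relative dimension $nj$, and duality gives
\[
H^0(Z_R, \omega_Z(L^{\boxtimes j})) = \Hom_R\big(H^{nj}(Z_R,-L^{\boxtimes j}),\, \omega_B \otimes R\big).
\]
Since $\overline X$ is flat, the K\"unneth formula holds in top degree, and we have a map
\[
H^n(\overline X_R,-L)^{\otimes j} = H^{nj}(\overline X^j_R,-L^{\boxtimes j}) \to H^{nj}(Z_R,-L^{\boxtimes j}).
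\]
It is an isomorphism generically. Over a DVR, duals of finite modules commute with tensor products. Dualizing and applying (ii) proves the claim.
\end{proof}

Call a $\bQ$-Cartier $\bQ$-divisor $G$ on $B$ \emph{good} if there is an $l>0$ such that $lG$ is Cartier and $V^{\otimes l}(lG)$ is generated at $b$ by global sections. If $G$ is good, then so is $G + tA$ for every rational $t \geq 0$.

\begin{claim}\label{clm.step}
If $G$ is good, then $(1-\theta)G + \theta G_\infty + \epsilon A$ is good for every rational $\epsilon>0$.
\end{claim}
\begin{proof}[Proof of claim]
Let $l$ be as in the definition. Since $f^*V^{\otimes l} \to \O(lL)$ is surjective, the base ideal $\mathfrak{b}$ of $l(L+G)$ on $\overline X$ is trivial over a neighborhood of $b$. Put
\[
G_1 = (1-\theta)G - \theta D - \gamma\delta_0A,
\]
so that $G_1 + \Lambda = (1-\theta)G + \theta G_\infty$. Let $j = a\nu$, where $\nu$ is large and divisible enough that $jG_1$ is Cartier.

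Let $Z$ be the normalized blowup of $\overline X^j$ along the product of the pullbacks of $\mathfrak b$ from the $j$ factors, and let $g : Z \to B$ be the projection. Over a neighborhood of $b$ the scheme $\overline X^j$ is regular and $Z = \overline X^j$. In particular $Y = g^{-1}(b)$ is $W^\nu$. On $Z$ we can write
\[
L_i + G \sim_{\bQ} P_i + E_i \qquad (1 \leq i \leq j),
\]
where $P_i$ is semiample and $E_i \geq 0$ is $\bQ$-Cartier and disjoint from $Y$. Regard $\overline X^j$ as $(\overline X^a)^\nu$, and let $\Gamma^{(\nu)}$ be the sum of the $\nu$ pullbacks of $\Gamma$ to $Z$. Then
\[
\tfrac{1}{q_0}\Gamma^{(\nu)} \sim_{\bQ} \theta\,(L^{\boxtimes j} - jD) - j\gamma\delta_0A.
\]
Set
\[
\Theta = \tfrac{1}{q_0}\Gamma^{(\nu)} + (1-\theta)\sum_i E_i, \qquad M = L^{\boxtimes j} + jG_1 + (d+1)A.
\]
Then
\[
M - \Theta - dA \sim_{\bQ} (1-\theta)\sum_i P_i + A.
\]
This divisor is semiample. A curve on which it is trivial must be contracted by $g$, and it cannot lie in $Y$ because $\sum P_i$ is ample on $Y$. So the associated morphism is quasi-finite along $Y$, and the divisor is big. Furthermore $\Theta|_Y = \frac{1}{q_0}\Gamma^{(\nu)}|_Y$ and $M|_Y \cong H^{\boxtimes\nu}$. Thus $(Y,\Theta|_Y,M|_Y)$ is $+$-injective by our choice of $q_0$.

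By Proposition~\ref{prop.lift} and cohomology and base change, $g_*\omega_Z(M)$ is generated at $b$ by global sections. By Claim~\ref{clm.lattice}, the same is true of
\[
V^{\otimes j}\big(j(G_1+\Lambda) + (c_0+d+1)A\big).
\]
Hence $G_1 + \Lambda + \frac{c_0+d+1}{j}A$ is good. Since $j$ is arbitrarily large, the claim follows.
\end{proof}

We return to the proof of the proposition. By Serre's theorem, $G_\infty + tA$ is good for $t \gg 0$. If it is good for some $t>0$, then Claim~\ref{clm.step} with $\epsilon = \theta t/2$ shows that it is good for $(1-\theta/2)t$. Therefore it is good for every rational $t>0$.

If $G$ is good, then taking the determinant of $V^{\otimes l}(lG)$ shows that $D+G$ is free at $b$. Hence
\[
\theta\,(D + G_\infty + tA) = \Lambda + (\theta t - \gamma\delta_0)A
\]
is free at $b$ for every rational $t>0$.
\end{proof}

We now remove the flatness hypothesis and return to $\bZ$.

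\begin{theorem}\label{thm.main}
Let $B$ be a normal integral flat projective $\bZ$-scheme with an ample divisor $A$. Let $U \subseteq B^0 \subseteq B$ be nonempty open subsets, and let $(X \to U, L)$ be a polarized Calabi--Yau family. Suppose that a $K$-trivial model is given over each of the finitely many points $\xi \in B^0 \setminus U$ of codimension one in $B$. Let $\Lambda$ be a Weil divisor on $B^0$ representing the extension of $\lambda$ defined by their Hodge lattices. Let $b \in U$ be a regular closed point.
\begin{itemize}
\item[(a)] On $B^0$, the divisor $\Lambda + tA$ is free at $b$ for every rational $t>0$.
\item[(b)] If the family has finite moduli at $b$, then $\Lambda - \delta A$ is free at $b$ for some rational $\delta>0$.
\end{itemize}
\end{theorem}

\begin{proof}
The residue field of $b$ is finite, say of characteristic $p$. Replace $L$ by a large and divisible multiple. Then $L$ is relatively very ample over $U$, has no higher cohomology on the fibers, and extends to a very ample line bundle on each of the given models $\cX_\xi$. By \eqref{eq.split} with $D=0$, we may also assume condition (i) of Proposition~\ref{prop.main}.

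Extend $f_*L$ to a torsion free coherent sheaf $V$ on $B$ whose stalk at each $\xi$ is $H^0(\cX_\xi,L)$. Let $\overline X$ be the closure of $X$ in $\bP(V)$. Over the local ring of $\xi$ it equals $\cX_\xi$. There is an open set $B^1 \subseteq B^0$, containing $U$ and all the $\xi$, over which $V$ is locally free, $\overline X$ is flat and $\Lambda$ is Cartier.

By blowing up outside $B^1$ \cite{RG} and normalizing, we obtain a projective birational morphism $\mu : \widetilde B \to B$, an isomorphism over $B^1$, with the following properties:
\begin{itemize}
\item $V|_{B^1}$ extends to a vector bundle on $\widetilde B$, which we still call $V$;
\item the closure of $X$ in $\bP(V)$, which we still call $\overline X$, is flat over $\widetilde B$;
\item $\Lambda|_{B^1}$ extends to a Cartier divisor $\widetilde\Lambda$;
\item $\widetilde B \setminus B^1$ is the support of an effective Cartier divisor $E$.
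\end{itemize}
At each $\xi$ the sheaf $\omega_{\cX_\xi/\O_\xi}$ is trivial, so
\[
H^n(\cX_\xi,-L)^\vee = H^0(\cX_\xi,\omega_{\cX_\xi/\O_\xi}(L)) = V(\widetilde\Lambda)_\xi.
\]
Thus the map in condition (ii) of Proposition~\ref{prop.main} is regular in codimension one on $B^1$. After adding a large multiple of $E$ to $\widetilde\Lambda$, it is regular in codimension one on $\widetilde B$, and hence everywhere.

Fix a sufficiently ample divisor $\widetilde A$ on $\widetilde B$. The scheme $\widetilde B \otimes \bZ_p$ is normal, and we apply Proposition~\ref{prop.main} to its connected component containing $b$. Global sections commute with the flat base change $\bZ \to \bZ_p$. So $\widetilde\Lambda + t\widetilde A$ is free at $b$ on $\widetilde B$ for every rational $t > -\gamma\delta_0$.

For $c \gg 0$, the divisor $c\widetilde A - \mu^*A$ is ample. Also $c\,\mu^*A - \widetilde A$ is free at $b$, because $\mu_*\O(-\widetilde A) \otimes \O_B(cA)$ is globally generated and $\mu$ is an isomorphism near $b$. Therefore (a) and (b) hold for $\widetilde\Lambda$ and $\mu^*A$. Push forward to $B$ and restrict to $B^0$. Since $B^1$ contains every codimension one point of $B^0$, the divisor $\widetilde \Lambda$ becomes $\Lambda$.
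\end{proof}

\begin{corollary}[Canonical bundle formula]\label{cor.CBF}
Theorem B holds.
\end{corollary}

\begin{proof}
Write $K_X \sim f^*G$ with $G$ Cartier. If $f$ is birational then $G \sim K_B$ and (a) is clear. The hypothesis of (b) presupposes relative dimension at least one, so we assume this from now on.

Let $U$ be a regular neighborhood of $b$ over which $f$ is smooth, and take $B^0 = B$. For the local ring $R$ of a codimension one point of $B$, the scheme $X_R$ is a $K$-trivial model with Hodge lattice $\O_B(G-K_B) \otimes R$. So $\Lambda \sim G - K_B$. Theorem~\ref{thm.main} provides an effective $\Delta_B$ avoiding $b$ which is $\bQ$-linearly equivalent to $G - K_B + tA$ in case (a), and to $G - K_B - \delta A$ in case (b).
\end{proof}

\section{Baily--Borel compactifications over the integers}\label{sec.BB}

We keep the notation of Theorem A and Section~\ref{subsec.models}. Let $C \subseteq C_{\bQ}$ be the graded subring of those sections of moderate growth which are regular on all of $S$. Sections of moderate growth are regular on $S_{\bQ}$, so $C \otimes \bQ = C_{\bQ}$.

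\begin{lemma}\label{lem.local}
For every closed point $s \in S^\circ$, there are finitely many homogeneous elements of $C$ of positive degree, generating a $\bZ$-algebra $C'$, such that $S \dashrightarrow \Proj C'$ is defined and quasi-finite near $s$.
\end{lemma}

\begin{proof}
We first construct a cover to which Theorem~\ref{thm.main} applies, taking care that it stays regular at one point above $s$.

\emph{Step 1: a compactification.} Choose an \'etale map $U_0 \to \cS$ from a regular integral affine scheme, with a closed point $b_0$ above $s$. By Zariski's main theorem, $U_0$ is an open subspace of the normalization $S_0$ of $S$ in $K_0 = K(U_0)$. By Chow's lemma \cite[Corollaire 5.7.14]{RG}, a blowup of $S_0$ with center disjoint from $U_0$ is quasi-projective over $\bZ$. Take a projective closure of this blowup. Then blow up outside $U_0$ so as to obtain a log resolution of the generic fiber, and normalize.

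We get a normal flat projective $\bZ$-scheme $B_0$ with open subsets $U_0 \subseteq S_0' \subseteq B_0$. Here $S_0' \to S$ is proper and generically finite, $(B_0)_{\bQ}$ is smooth, and the complement of $(U_0)_{\bQ}$ is an SNC divisor. By (M2), $\bM$ descends to $(B_0)_{\bQ}$.

\emph{Step 2: divisors over $S$.} Let $\xi_1,\dots,\xi_l$ be the codimension one points of $S_0'$ outside $U_0$. \'Etale locally on $S$, the stack $\cS$ is the quotient by a finite group of a scheme finite over $S$. Hence there is a finite Galois extension $K_1/K_0$ such that $\Spec K_1 \to \cS$ extends over every DVR of $K_1$ above a $\xi_i$. Write $K_1 = K_0[T]/(P)$, with $P$ monic and integral at the $\xi_i$.

By the Chinese remainder theorem in the semilocal ring of $b_0,\xi_1,\dots,\xi_l$, there is a monic polynomial $P'$ of the same degree which is as close as we like to $P$ at each $\xi_i$, and which has separable reduction at $b_0$. Let $K'$ be a field factor of $K_0[T]/(P')$, and let $B'$ be the normalization of $B_0$ in $K'$. Then $B' \to B_0$ is \'etale at a point $b'$ above $b_0$.

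By Krasner's lemma, the henselizations of $K'$ above $\xi_i$ are isomorphic to those of $K_1$. So $\Spec K' \to \cS$ extends over them. Such extensions are unique because $\cS$ is separated. By \'etale descent, $\Spec K' \to \cS$ extends over every codimension one point of $B'$ lying above $S_0'$.

\emph{Step 3: divisors of characteristic zero.} Choose $t \in K'$ which is part of a regular system of parameters at $b'$, and which is a uniformizer at each of the finitely many codimension one points of $B'_{\bQ}$ not above $S_0'$. Let $B$ be the normalization of $B'$ in $K'(t^{1/e})$, with $e$ divisible enough for (M1) at these points. The ring $\O_{B',b'}[t^{1/e}]$ is regular and local. Thus $B$ has a regular point $b$ above $b'$.

Let $U$ and $S'$ be the preimages in $B$ of $U_0$ and $S_0'$, and put $B^0 = S' \cup B_{\bQ}$. The family over $U$ has finite moduli. At the codimension one points of $S'$ we have smooth models by Step 2. At the other codimension one points of $B^0$ we have log canonical $K$-trivial models by (M1). The resulting divisor $\Lambda$ is the pullback of $\lambda$ on $S'$. By (M2), on $B_{\bQ}$ it is the pullback of the moduli part of $(B_0)_{\bQ}$, and so it determines $\bM$.

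\emph{Step 4: descent.} Let $A$ be ample on $B$. By Theorem~\ref{thm.main}(b) there are $\delta>0$ and a sufficiently divisible $k$ such that $k\delta A$ is very ample and $k(\Lambda - \delta A)$ has a section on $B^0$ not vanishing at $b$. Multiplying it by sections of $k\delta A$, we get sections $\sigma_0,\dots,\sigma_N$ of $k\Lambda$ which define an immersion near $b$.

Each $\sigma_i$ is regular on $S'$ and is a section of $k\bM$. Consider its characteristic polynomial for the field extension $K(B)/K(S)$. The coefficients are rational sections of multiples of $k\lambda$. Because $S' \to S$ is proper, $\sigma_i$ is integral at every extension to $K(B)$ of the valuation of a prime divisor of $S$. So the coefficients are regular on the normal space $S$. Likewise $\sigma_i$ satisfies the bound given by $k\bM$ at every extension of every divisorial valuation of $K(S)$ over $\bQ$, so the coefficients have moderate growth. Hence they lie in $C$. Let $C'$ be the $\bZ$-algebra they generate.

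The algebra $C'' = C'[\sigma_0,\dots,\sigma_N]$ is finite over $C'$, so $\Proj C'' \to \Proj C'$ is a finite morphism. The map $B \dashrightarrow \Proj C''$ is defined and quasi-finite at $b$, and hence so is $B \dashrightarrow \Proj C'$. In particular some element of $C'$ of positive degree does not vanish at $s$, so $S \dashrightarrow \Proj C'$ is defined there. Finally, $U \to S$ is open, being quasi-finite and dominant with integral source and normal target. Since $b$ is isolated in its fiber over $\Proj C'$, so is $s$.
\end{proof}

\begin{theorem}\label{thm.BB}
Theorem A holds.
\end{theorem}

\begin{proof}
The conclusion of Lemma~\ref{lem.local} persists when $C'$ is enlarged. The space $S^\circ$ is of finite type over $\bZ$, so it is covered by finitely many of the neighborhoods which the lemma provides. Also $C \otimes \bQ = C_{\bQ}$ is finitely generated. Hence there is a subalgebra $C' \subseteq C$, generated over $\bZ$ by finitely many homogeneous elements of positive degree, such that
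\begin{itemize}
\item $S^\circ \to \Proj C'$ is a quasi-finite morphism, and
\item $C' \otimes \bQ$ agrees with $C_{\bQ}$ in positive degrees.
\end{itemize}
Let $S^*$ be the normalization of $\Proj C'$. It is flat and projective over $\bZ$, and its generic fiber is $\Proj C_{\bQ} = S_{\bQ}^{\mathrm{BB}}$. The ample $\bQ$-line bundle $\O(1)$ pulls back to $\lambda$ on $S^\circ$.

Quasi-finiteness shows that $\bM$ is big. Since $C_{\bQ}$ is its full section ring in degrees divisible by $r$, the map $S^\circ \to S^*$ is birational. It is also separated and quasi-finite, and its target is normal. By Zariski's main theorem it is an open immersion.
\end{proof}

\begin{remark}
The b-semiampleness theorem (M3) is used only for part (b) of Theorem A. The ampleness of $\lambda$ on $S^\circ$ does not depend on it.
\end{remark}

\begin{corollary}
Let $W$ be any scheme with a morphism to the regular locus of $\cS$, and let $f : X \to W$ be the induced family. Then $f_*\omega_{X/W}$ is semiample. In particular, if $W$ is a normal variety over a perfect field, then for every $Q \in W$ there is a $\bQ$-divisor $\Delta_W \geq 0$ with $Q \notin \Supp\Delta_W$ and $K_X \sim_{\bQ} f^*(K_W+\Delta_W)$.
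\end{corollary}

\begin{proof}
Pull back sections of a very ample multiple of $\lambda$ from $S^*$.
\end{proof}

Suppose here that $W$ has characteristic $p$ and that the generic fiber is Frobenius split. The divisor of \c
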